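\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Gr}{Gr}
\allowdisplaybreaks

\begin{document}
\title[Multi-valued SDEs with measurable drifts]{Strong Solutions of Multi-valued
Stochastic Differential Equations with Measurable Drifts}
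\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong existence and pathwise uniqueness for multivalued stochastic
differential equations in $\R^m$ with a bounded measurable drift and a Lipschitz
non-degenerate diffusion coefficient. This covers reflection in an arbitrary convex
domain. For convex potentials and additive noise we prove a dimension-free version.
It gives pathwise uniqueness from \emph{every} starting point for stochastic evolution
equations in Hilbert space with a bounded measurable drift, including the stochastic
heat equation with reflection.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the multivalued stochastic differential equation
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\dif X(t)\in b(t,X(t))\dif t+\sigma(X(t))\dif W(t)-A(X(t))\dif t,\\
X(0)=x\in\overline{D(A)},
\end{array}\right.
\end{equation}
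where $A$ is a maximal monotone operator on $\R^m$ and $W$ is a Brownian motion.
It includes diffusions reflected in convex domains \cite{Ta} and particle systems with
electrostatic repulsion \cite{CL}.

C\'epa \cite{Ce} solved Eq.~\eqref{eq} for Lipschitz coefficients, and Zhang \cite{Zh}
allowed $b$ to be one-sided Lipschitz. In that setting Ren, Xu and Zhang \cite{RXZ} proved
the Freidlin--Wentzell large deviation principle. This theory rests on the fact that a
monotone drift does not increase the distance between two solutions. It therefore admits
a discontinuous drift only if the jumps have the dissipative sign.

When $A=0$ there is a second source of uniqueness. By the theorem of Zvonkin \cite{Zv}
and Veretennikov \cite{Ve}, non-degenerate noise makes the equation strongly well posed
for every bounded measurable $b$. It is natural to ask whether the two mechanisms can be
combined. Positive answers are known for reflection in dimension one \cite{ZhT} and in
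smooth domains \cite{YZ,Wa2}, and for singular drifts that keep the process away from the
boundary \cite{GK,KR}. The obstacle in general is that Zvonkin's change of variables
destroys monotonicity. Repairing this calls for boundary regularity which a general convex
domain does not provide. Nor is the boundary automatically harmless: pathwise uniqueness
can fail for Brownian motion obliquely reflected in a quadrant \cite{BB}.

The same question arises in a Hilbert space $H$, for the equation
\begin{equation}\label{eqH}
\dif X(t)\in-LX(t)\dif t-\partial\psi(X(t))\dif t+b(t,X(t))\dif t+\dif W(t),\qquad X(0)=x,
\end{equation}
with $L$ self-adjoint and positive, $\psi$ convex, and $W$ cylindrical. For $\psi=0$ and
bounded measurable $b$, Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR} proved
pathwise uniqueness for \emph{almost every} $x$ with respect to the Gaussian invariant
measure. Da Prato, Flandoli, R\"ockner and Veretennikov \cite{DFRV} added a sufficiently
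regular convex potential, again with a restriction on the initial condition. The results
for every $x$ that we know of require $b$ to be H\"older continuous \cite{DF,ABGS}, to be
a superposition operator \cite{GP}, or to have very rapidly decaying components \cite{Wr}.
To our knowledge, the case of a general bounded measurable drift and an arbitrary starting
point has remained open, even for $\psi=0$.

We settle both questions. Theorem \ref{ThA} extends Veretennikov's theorem to
Eq.~\eqref{eq} for every operator in C\'epa's class. Theorem \ref{ThB} extends it to every
limit of finite-dimensional uniformly convex gradient diffusions, from every starting
point. Corollary \ref{Cor} applies this to Eq.~\eqref{eqH}. We do not treat unbounded $b$,
and in infinite dimensions we treat only gradient operators and additive noise.

Both proofs use a linear parabolic system for the second moment of the Jacobian of the
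flow. For $A=0$, moment equations of this kind appear in \cite{BFGM,Kr2}. In $\R^m$ we use
the system on balls where $A$ is bounded, and we follow the logarithm of the distance
between two solutions, an idea familiar from \cite{CD,CJ}. In Hilbert space we estimate the
system in $L^p$ of the invariant measure. There the Bochner identity, which also underlies
the Sobolev estimates of \cite{DFRV}, makes the constants independent of the dimension and
of the potential. Wang's Harnack inequality \cite{Wa1} then lets us fix the starting point.
In both proofs each dyadic scale costs a small constant. An error made at scale $\delta$ is
thus amplified only by a small power of $1/\delta$, which is enough for uniqueness.

Section 2 collects the known facts that we need. Section 3 contains the main results and
their proofs. The letter $C$ stands for a constant that may change from line to line.

\section{Preliminaries}

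We write $|\cdot|$ for Euclidean, Hilbert and Hilbert--Schmidt norms, $B(x,r)$ for an open
ball, and $|K|_t$ for the total variation of $K$ on $[0,t]$. For a vector field $b$ we put
$(Db)_{ij}=\partial_jb_i$. Filtrations satisfy the usual conditions.

Let $A$ be maximal monotone on $\R^m$, with domain $D(A)$ and graph $\Gr(A)$, and suppose
that $O:=\mathrm{Int}\,D(A)$ is not empty. Then $\overline{D(A)}=\overline O$. The operator
is locally bounded in $O$ and unbounded near every point of $\partial O$ \cite{Ro1}, and it
is single-valued almost everywhere in $O$ \cite{AA}.

\begin{lemma}\label{ext}
If $|A|\le M/2$ on a ball $B\subset O$, there is a Borel monotone map $\alpha:\R^m\to\R^m$
with $|\alpha|\le M$ and $A(y)=\{\alpha(y)\}$ for a.e. $y\in B$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the normal cone operator of the closed ball of radius $M$ about the origin.
By the sum theorem \cite{Ro2}, $(A^{-1}+\Gamma)^{-1}$ is maximal monotone. Its values are
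bounded by $M$, so it is defined everywhere. It extends $A|_B$. Take its minimal section.
\end{proof}

In the rest of this section, $b$ is bounded and Borel, and $\sigma:\R^m\to\R^{m\times m}$
is bounded and Lipschitz with bounded inverse.

\begin{definition}\label{def}
A solution of Eq.~\eqref{eq} is a pair $(X,K)$ of continuous adapted processes such that
$X$ takes values in $\overline O$, $K$ has locally finite variation, $K(0)=0$,
\[
\dif X=b(t,X)\dif t+\sigma(X)\dif W-\dif K,
\]
and, almost surely, the measure $\la X-u,\dif K-v\,\dif t\ra$ is nonnegative for all
$(u,v)\in\Gr(A)$.
\end{definition}

Approximation by step functions shows that this agrees with the definition in \cite{Ce,RXZ}.

\begin{proposition}\label{cepa}
\begin{enumerate}[\rm(i)]
\item For $b=0$, Eq.~\eqref{eq} has a unique strong solution.
\item Any two solutions satisfy $\la X-X',\dif K-\dif K'\ra\ge0$.
\item If $X(0)$ is bounded, then $\E|K|_t<\infty$ for all $t$.
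\item While $X\in O$, we have $\dif K=\xi\,\dif t$ with $\xi(t)\in A(X(t))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Parts (i) and (ii) are in \cite{Ce}. It is also shown there that, for some $u_0\in O$ and
$c>0$,
\[
\int_0^t\la X-u_0,\dif K\ra\ge c|K|_t-C\int_0^t(1+|X-u_0|)\dif s.
\]
It\^o's formula for $|X-u_0|^2$ then gives (iii). For (iv), write
$\dif K=\xi\,\dif t+\nu\,\dif\lambda$ with $\lambda$ singular and $|\nu|=1$. For $(u,v)$ in a
countable dense subset of $\Gr(A)$ we have $\la X-u,\xi-v\ra\ge0$ a.e.\ and
$\la X-u,\nu\ra\ge0$ $\lambda$-a.e. The first inequality gives $\xi\in A(X)$ by maximality.
The second cannot hold for all these $u$ when $X\in O$.
\end{proof}

We shall use three classical facts about non-degenerate diffusions.

\begin{proposition}\label{classical}
\begin{enumerate}[\rm(i)]
\item {\rm(\cite{Ve,GK,GM})} The equation $\dif Y=b(t,Y)\dif t+\sigma(Y)\dif W$ has a unique
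strong solution, and uniqueness also holds up to stopping times. The solutions with
mollified coefficients converge to it in probability, locally uniformly in time.
\item {\rm(\cite{Ba})} Let $\Xi=\int_0^\cdot\beta\,\dif s+\int_0^\cdot\varsigma\,\dif W$ with
$\beta,\varsigma,\varsigma^{-1}$ adapted and bounded. Then $\Xi$ spends no time in Lebesgue
null sets. If $g$ is Lipschitz and $g(0)=0$, then $P(\sup_{[0,1]}|\Xi-g|<1)\ge c$, where
$c>0$ depends only on $m$, these bounds and the Lipschitz constant of $g$.
\item {\rm(\cite{Kr1} and parabolic Sobolev embedding)} Let $p>m+2$, $a=\sigma\sigma^*$, and
let $\lambda$ be large. If $u,\nabla u\in L^p([0,1]\times\R^m)$, $u(1,\cdot)=0$ and
\[
\partial_su+\tfrac12\Div(a\nabla u)-\lambda u=\Div f+f_0,
\]
then
\[
\lambda\|u\|_p+\sqrt\lambda\|\nabla u\|_p\le C(\sqrt\lambda\|f\|_p+\|f_0\|_p),\qquad
\|u\|_\infty\le C_\lambda(\|f\|_p+\|f_0\|_p).
\]
The constant $C$ and the threshold for $\lambda$ depend only on $m$, $p$, the bounds on
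$\sigma,\sigma^{-1}$ and the Lipschitz constant of $\sigma$.
\end{enumerate}
\end{proposition}

Next we recall some facts about gradient diffusions. Call $\varphi\in C^\infty(\R^n)$
\emph{$c_0$-regular} if $D^2\varphi\ge c_0I$, with $c_0>0$, and all its derivatives of order
at least two are bounded. The equation
\begin{equation}\label{lang}
\dif Z=-\nabla\varphi(Z)\dif t+\dif W
\end{equation}
has generator $\cL=\frac12\Delta-\nabla\varphi\cdot\nabla$, semigroup $P_t$, and reversible
probability measure $\mu\propto e^{-2\varphi}\dif y$. Wang's Harnack inequality \cite{Wa1} and
the local Poincar\'e inequality \cite{BGL} state that
\begin{equation}\label{harnack}
(P_tF(x))^2\le e^{|x-y|^2/t}P_t(F^2)(y),\qquad P_t(F^2)-(P_tF)^2\le t\,\mathrm{Lip}(F)^2.
\end{equation}
The adjoint of $\nabla$ in $L^2(\mu)$ is $\nabla^*\xi=-\Div\xi+2\nabla\varphi\cdot\xi$. For a
smooth vector field $\xi$ that is bounded together with its derivatives, the relation
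$\partial_j\nabla^*\xi=\nabla^*\partial_j\xi+2(D^2\varphi\,\xi)_j$ gives the Bochner identity
\begin{equation}\label{bochner}
\int(\nabla^*\xi)^2\dif\mu=\int\big[\tr((D\xi)^2)+2\la D^2\varphi\,\xi,\xi\ra\big]\dif\mu .
\end{equation}

Finally, let $W$ be a cylindrical Wiener process on a separable Hilbert space $H$, over a
time interval $[0,T]$. For a progressively measurable $\beta$ with $|\beta|\le N$, put
$W^\beta=W+\int_0^\cdot\beta\,\dif s$. By Girsanov's theorem the laws of $W^\beta$ and $W$ are
equivalent, and by the Cauchy--Schwarz inequality
\begin{equation}\label{girs}
\E F(W^\beta)\le e^{N^2T/2}\big(\E F(W)^2\big)^{1/2},\qquad F\ge0.
\end{equation}

\section{Main Results and Proofs}

In finite dimensions our assumptions are the following.
\begin{enumerate}[\bf(H1)]
\item $A$ is maximal monotone on $\R^m$ and $\mathrm{Int}\,D(A)\ne\emptyset$.
\item $b:[0,\infty)\times\R^m\to\R^m$ is bounded and Borel, and
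$\sigma:\R^m\to\R^{m\times m}$ is bounded and Lipschitz with bounded inverse.
\end{enumerate}

\begin{theorem}\label{ThA}
Under {\bf(H1)} and {\bf(H2)}, for every $x\in\overline{D(A)}$, Eq.~\eqref{eq} has a strong
solution and pathwise uniqueness holds.
\end{theorem}

\begin{remark}
If $A$ is the normal cone operator of a closed convex set with non-empty interior, the
theorem covers diffusions with bounded measurable drift reflected in that set. No regularity
of the boundary is needed. The theorem also covers measurable perturbations of the particle
systems of \cite{CL}, including the regime in which particles collide.
\end{remark}

We turn to the Hilbert space setting. Fix $T>0$ and an orthonormal basis $(e_k)$ of $H$, and
identify $\R^n$ with the span of $e_1,\dots,e_n$. It is convenient to describe the equation
without $b$ by its solution map $\Phi$, that is, by a continuous adapted $H$-valued process
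$\Phi(W)$ on Wiener space.
\begin{enumerate}[\bf(H3)]
\item There are $c_0>0$, $c_0$-regular functions $\varphi_n$ on $\R^{d_n}$ and points
$x_n\in\R^{d_n}$ such that the corresponding solutions $\Phi_n(W)$ of \eqref{lang}, started at
$x_n$ and driven by the first $d_n$ coordinates of $W$, converge to $\Phi(W)$ in probability
in $C([0,T];H)$.
\end{enumerate}
The equation with an additional bounded drift $b$ is
\begin{equation}\label{eqPhi}
X=\Phi\Big(W+\int_0^\cdot b(s,X(s))\dif s\Big),
\end{equation}
for a continuous adapted process $X$. Its right side is well defined because the law of the
argument is equivalent to that of $W$. When $\Phi$ is the solution map of a strongly well-posed
equation, Girsanov's theorem shows that \eqref{eqPhi} is equivalent to that equation with
$b(t,X)\dif t$ added.

\begin{theorem}\label{ThB}
Assume {\bf(H3)}, and let $b:[0,T]\times H\to H$ be bounded and Borel. Then Eq.~\eqref{eqPhi}
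has a solution $X^b$ adapted to the filtration of $W$. Every solution, on any stochastic basis,
coincides with $X^b$. Moreover, if $|b|,|b'|\le N$ and $\eps\in(0,1)$, then
\begin{equation}\label{stab}
\sup_{t\le T}\E|X^b(t)-X^{b'}(t)|\le
C\int_0^Ts^{-\eps}\big\|(b-b')(s,\Phi(W)(s))\big\|_{L^4(\Omega)}\dif s,
\end{equation}
where $C$ depends only on $\eps,N,T$ and $\Phi$.
\end{theorem}

Let $L$ be a positive self-adjoint operator on $H$ with $\tr L^{-1+\delta}<\infty$ for some
$\delta\in(0,1)$, as in \cite{DFPR}, and let $\gamma=\mathcal N(0,\frac12L^{-1})$. For a convex
function $\psi$, let $|\partial^0\psi|$ be the minimal norm of a subgradient, with value
$+\infty$ where there is none.

\begin{corollary}\label{Cor}
For every bounded Borel $b:[0,T]\times H\to H$, Eq.~\eqref{eqH} has a pathwise unique strong
solution in each of the following cases.
\begin{enumerate}[\rm(i)]
\item $\psi=0$ and $x\in H$ is arbitrary. Solutions are mild solutions.
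\item $\psi:H\to[0,\infty]$ is convex and lower semicontinuous,
$\int|\partial^0\psi|^2\dif\gamma<\infty$, and $x\in H$ is arbitrary. Solutions are those of
\eqref{eqPhi}, with $\Phi$ the limit of the Yosida approximations. They include every mild
solution whose selection from $\partial\psi(X)$ is a.s.\ square integrable in time.
\item $H=L^2(0,1)$, $-L$ is the Dirichlet Laplacian, $\psi$ is the indicator function of
$\{u\ge0\}$, and $x\ge0$ is continuous and vanishes at $0$ and $1$. Solutions are understood
in the sense of Nualart and Pardoux \cite{NP}.
\end{enumerate}
\end{corollary}

\subsection{Proof of Theorem \ref{ThA}}

Fix $N\ge1$ bounding $|b|$, $|\sigma|$, $|\sigma^{-1}|$ and the Lipschitz constant of $\sigma$.
In this subsection constants depend only on $m$ and $N$, unless we say otherwise. The first
lemma shows that a small measurable perturbation of a bounded monotone drift is almost
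non-expansive.

\begin{lemma}\label{step}
There is $\kappa_0\in(0,1)$ with the following property. Let $\alpha:\R^m\to\R^m$ be Borel and
monotone with $|\alpha|\le1$. Suppose that $|b|$ and the Lipschitz constant of $\sigma$ are at
most $\kappa\le\kappa_0$. Let $Y,Y'$ solve
\[
\dif Y=(b(t,Y)-\alpha(Y))\dif t+\sigma(Y)\dif W
\]
from $y,y'$. Then, for every stopping time $\zeta\le1$,
\[
\E|Y(\zeta)-Y'(\zeta)|^2\le(1+C\kappa)|y-y'|^2.
\]
\end{lemma}
\begin{proof}
Mollification preserves monotonicity. By Proposition \ref{classical}(i) and Fatou's lemma, we
may therefore assume that the coefficients are smooth with bounded derivatives. Put
$\hat b=b-\alpha$, let $\sigma_k$ be the columns of $\sigma$, and let $J_{s,t}$ be the Jacobian
of the flow. Define
\[
F=Db+Db^*+\sum_kD\sigma_k^*D\sigma_k,\qquad
U(s,y)=\E_{s,y}\int_s^1J_{s,t}^*F(t,Y(t))J_{s,t}\,\dif t .
\]
The symmetric matrix $U$ is bounded, with bounded derivatives in $y$, and $U(1,\cdot)=0$. The
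backward Kolmogorov equation for the pair $(Y,Jv)$ reads
\begin{multline*}
\partial_sU+\tfrac12a:D^2U+\hat b\cdot\nabla U+D\hat b^*U+UD\hat b+F\\
+\sum_k\big[D\sigma_k^*UD\sigma_k+D\sigma_k^*(\sigma_k\cdot\nabla U)
+(\sigma_k\cdot\nabla U)D\sigma_k\big]=0,
\end{multline*}
where $a=\sigma\sigma^*$. Since
$U_{li}\partial_j\hat b_i=\partial_j(U_{li}\hat b_i)-\hat b_i\partial_jU_{li}$, each entry $u$
of $U$ satisfies $\partial_su+\frac12\Div(a\nabla u)=\Div f+f_0$ with
\[
|f|\le C(\kappa+|U|),\qquad |f_0|\le C(\kappa+|U|+|\nabla U|).
\]

Fix $y_0$, and put $\omega(y)=\exp(-\sqrt{1+|y-y_0|^2})$ and
$\tilde U=e^{\lambda(s-1)}\omega U$. The entries of $\tilde U$ satisfy the equation in
Proposition \ref{classical}(iii), with
\[
|f|\le C(\kappa\omega+|\tilde U|),\qquad|f_0|\le C(\kappa\omega+|\tilde U|+|\nabla\tilde U|),
\]
where $C$ does not depend on $\lambda$. Take $p=m+3$. For $\lambda$ large, the terms containing
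$\tilde U$ can be absorbed, and we get $\|\tilde U\|_p+\|\nabla\tilde U\|_p\le C\kappa$. Hence
$\|\tilde U\|_\infty\le C\kappa$. Since $y_0$ is arbitrary, $\|U\|_\infty\le C_1\kappa$ with
$C_1=C_1(m,N)\ge1$.

Let $z(t)=J_{0,t}v$. The process $\la U(t,Y(t))z(t),z(t)\ra+\int_0^t\la Fz,z\ra\dif s$ is a
martingale. As $D\alpha+D\alpha^*\ge0$, the process $|z(t)|^2-\int_0^t\la Fz,z\ra\dif s$ is a
supermartingale. Adding the two and stopping at $\zeta$ gives
\[
(1-C_1\kappa)\E|z(\zeta)|^2\le(1+C_1\kappa)|v|^2.
\]
Take $\kappa_0=1/(2C_1)$ and $v=y-y'$, and integrate over starting points on the segment from
$y'$ to $y$.
\end{proof}

Put $r_0=\kappa_0/N$. We measure the scale on which $A$ is under control by
\[
\ell(y)=\sup\big\{r\in(0,r_0]:\ B(y,r)\subset O\text{ and }|A|\le1/r\text{ on }B(y,r)\big\},
\]
with $\sup\emptyset=0$. The admissible radii form an interval, and $\ell$ is $1$-Lipschitz.

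In the next two lemmas the initial value is a bounded random variable, and $b$ may depend on
an $\cF_0$-measurable parameter. We write $\Xi=X+K$, so that
$\dif\Xi=b\,\dif t+\sigma\,\dif W$.

\begin{lemma}\label{occ}
Let $(X,K)$ be a solution of Eq.~\eqref{eq}. For $0<r\le r_0/2$ and $t>0$,
\[
\E\int_0^t1_{\{\ell(X(s))\le r\}}\dif s\le Cr\,\E|K|_{t+r^2}.
\]
\end{lemma}
\begin{proof}
Let $\tau$ be a stopping time, and work on the event where $\tau<\infty$ and
$\ell(X(\tau))\le r$. The radius $2r$ is not admissible at $X(\tau)$, and $A$ is unbounded near
each point of $\partial O$. So there is $(u,v)\in\Gr(A)$ with
\[
|u-X(\tau)|<2r,\qquad|v|>1/(2r).
\]
We choose it measurably from a countable dense subset of $\Gr(A)$. Put $e=v/|v|$ and
$\Delta=|K|_{\tau+r^2}-|K|_\tau$.

By scaling and Proposition \ref{classical}(ii), with conditional probability at least $c>0$,
\[
|\Xi(\tau+s)-\Xi(\tau)-12re|<r\qquad\text{for all }s\in[r^2/2,r^2].
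\]
Suppose that this event occurs and that $\Delta\le r$. Then $|X-u-12re|\le4r$ on
$[\tau+r^2/2,\tau+r^2]$. On this interval we therefore have $|X-u|\le16r$ and
$\la X-u,v\ra\ge8r|v|\ge4$. By Definition \ref{def},
\[
16r\Delta\ge\int_{\tau+r^2/2}^{\tau+r^2}\la X-u,\dif K\ra\ge2r^2.
\]
Thus $\Delta\ge r/8$ on the event in any case, and $\E[\Delta\,|\,\cF_\tau]\ge cr/8$.

Now let $\tau_1$ be the first time at which $\ell(X)\le r$, and $\tau_{j+1}$ the first such time
after $\tau_j+r^2$. The occupation time in the statement is at most $r^2\#\{j:\tau_j\le t\}$,
and we have shown that $(cr/8)\,\E\#\{j:\tau_j\le t\}\le\E|K|_{t+r^2}$.
\end{proof}

The following estimate is the core of the proof.

\begin{lemma}\label{sep}
If $(X,K)$ and $(X',K')$ are solutions driven by the same $W$ and $X(0)=X'(0)$, then for all
$t>0$
\[
P\Big(\sup_{s\le t}|X(s)-X'(s)|>0\Big)\le C\,\E|K|_{2t}.
\]
\end{lemma}
\begin{proof}
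Put $r_1=(r_0/2)\wedge\sqrt t$, and fix $\eta>0$ and $\delta\in(0,r_1)$. Set
\[
z=X-X',\qquad Q=|z|^2+\delta^2,\qquad\zeta=t\wedge\inf\{s:|z(s)|=\eta\}.
\]

\emph{Step 1.} By It\^o's formula and Proposition \ref{cepa}(ii), for $0<r\le1$ the drift of
$|z|^2$ is at most
\[
4N|z|+N^2|z|^2\le(2N/r+N^2)|z|^2+2Nr.
\]
Let $\tau\le\tau'\le\tau+r^2$ be stopping times, with $r$ measurable with respect to $\cF_\tau$.
Gronwall's inequality gives
\begin{equation}\label{far}
\E[Q(\tau')\,|\,\cF_\tau]\le(1+Cr)Q(\tau)\qquad\text{on }\{Q(\tau)\ge r^2\}.
\end{equation}

\emph{Step 2.} Define $\tau_0=0$ and
\[
\rho_n=\tfrac14\big(\ell(X(\tau_n))\vee\delta\big),\qquad
\tau_{n+1}=(\tau_n+\rho_n^2)\wedge\inf\{s>\tau_n:|X(s)-X(\tau_n)|=\rho_n\}.
\]
Since $\rho_n\ge\delta/4$ and $X$ is continuous, $\tau_n\to\infty$. We claim that
\begin{equation}\label{one}
\E[Q(\tau_{n+1}\wedge\zeta)\,|\,\cF_{\tau_n}]\le(1+C\rho_n)Q(\tau_n)
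\qquad\text{on }\{\tau_n<\zeta\}.
\end{equation}
If $Q(\tau_n)\ge\rho_n^2$, this is \eqref{far}. Otherwise $\ell(X(\tau_n))=4\rho_n$ and
$|z(\tau_n)|<\rho_n$. Let $\tau'$ be the minimum of $\tau_{n+1}\wedge\zeta$ and the first time
after $\tau_n$ at which $|z|=\rho_n$. On $[\tau_n,\tau']$ both solutions stay in the ball
$B(X(\tau_n),3\rho_n)\subset O$, where $|A|\le1/(3\rho_n)$.

Condition on $\cF_{\tau_n}$, and let $\alpha$ be given by Lemma \ref{ext} for this ball, with
$M=1/\rho_n$. By Propositions \ref{cepa}(iv) and \ref{classical}(ii), on $[\tau_n,\tau']$ both
processes solve the equation with drift $b-\alpha$. Rescale space by $\rho_n$ and time by
$\rho_n^2$. The monotone drift is then bounded by $1$, while the remaining drift and the
Lipschitz constant of the diffusion coefficient are bounded by $N\rho_n\le\kappa_0$. Local
uniqueness and Lemma \ref{step} give
\[
\E[Q(\tau')\,|\,\cF_{\tau_n}]\le(1+C\rho_n)Q(\tau_n).
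\]
If $\tau'<\tau_{n+1}\wedge\zeta$, then $Q(\tau')\ge\rho_n^2$, and \eqref{far} applies to the
rest of the interval. This proves \eqref{one}.

Take logarithms in \eqref{one} by Jensen's inequality and sum over $n$. As
$\delta^2\le Q\le\delta^2+\eta^2$ up to time $\zeta$, we obtain
\begin{equation}\label{log}
2\log(\eta/\delta)\,P\Big(\sup_{s\le t}|z(s)|\ge\eta\Big)\le\E\log\frac{Q(\zeta)}{\delta^2}
\le C\,\E\sum_n\rho_n1_{\{\tau_n<t\}}.
\end{equation}

\emph{Step 3.} Write $\Delta$ for increments over $[\tau_n,\tau_{n+1}]$. At least one of
$\Delta\tau=\rho_n^2$, $\Delta|K|\ge\rho_n/2$ and $|\Delta\Xi|\ge\rho_n/2$ holds. Since
$\E[|\Delta\Xi|^2|\cF_{\tau_n}]\le C\E[\Delta\tau|\cF_{\tau_n}]$, it follows that
\[
\rho_n\le C\,\E\big[\Delta\tau/\rho_n+\Delta|K|\,\big|\,\cF_{\tau_n}\big].
\]
On $[\tau_n,\tau_{n+1}]$ we have $\ell(X)\vee\delta\le5\rho_n$. For the interval containing $t$
we use $\Delta\tau/\rho_n\le1$. Hence
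\[
\E\sum_n\rho_n1_{\{\tau_n<t\}}\le
C\Big(1+\E|K|_{t+1}+\E\int_0^t\frac{\dif s}{\ell(X(s))\vee\delta}\Big).
\]
Moreover,
\[
\frac1{\ell\vee\delta}\le\frac1{r_1}+\int_\delta^{r_1}1_{\{\ell\le r\}}\frac{\dif r}{r^2}.
\]
By Lemma \ref{occ} and Proposition \ref{cepa}(iii), the right side of \eqref{log} is therefore
at most $C\log(1/\delta)\,\E|K|_{2t}+C'$, with $C'$ finite and independent of $\delta$. Divide
by $\log(1/\delta)$, let $\delta\to0$, and then let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
Let $X,X'$ be solutions from $x$ driven by the same $W$, and let
$\tau=\inf\{s:X(s)\ne X'(s)\}$. If $P(\tau<\infty)>0$, then for some $M$ the event
$\{\tau\le M,\ |X(\tau)|\le M\}\in\cF_\tau$ has positive probability. Condition on this event
and shift time by $\tau$. We obtain two solutions, with drift $b(\tau+\cdot,\cdot)$ and the
same bounded initial value, which almost surely differ somewhere on every interval $[0,t]$.

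For these solutions Lemma \ref{sep} gives $1\le C\,\E|K|_{2t}$ for all $t>0$. This is
impossible, since $\E|K|_{2t}\to0$ as $t\to0$ by dominated convergence. So pathwise uniqueness
holds. A weak solution exists by Proposition \ref{cepa}(i) and Girsanov's theorem, and the
Yamada--Watanabe theorem \cite{Ku} shows that it is strong.
\end{proof}

\subsection{Proof of Theorem \ref{ThB}}

We first work in $\R^n$, with constants that depend neither on $n$ nor on the potential. Let
$\varphi$ be $c_0$-regular, let $b\in C_b^\infty([0,T]\times\R^n;\R^n)$ with $|b|\le N$, where
$N\ge1$, and consider
\begin{equation}\label{smooth}
\dif Y=(b(t,Y)-\nabla\varphi(Y))\dif t+\dif W,\qquad Y(0)=x.
\end{equation}
The Jacobian of the flow satisfies $\partial_tJ_{s,t}=(Db-S)(t,Y(t))J_{s,t}$, where
$S=D^2\varphi\ge0$.

\begin{lemma}\label{Lp}
For $0\le s<t\le T$ there is a function $g_{s,t}\ge1$ on $\R^n$ such that
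\[
\E_{s,y}|J_{s,t}v|^2\le g_{s,t}(y)|v|^2\qquad\text{for all }y,v\in\R^n,
\]
and, for all $p\ge1$ and $\eta\in(0,1]$,
\[
\log\|g_{s,t}\|_{L^p(\mu)}\le\eta+64pN^2(t-s)/\eta^2 .
\]
\end{lemma}
\begin{proof}
Fix $t$ and put
\[
U(s,y)=\E_{s,y}\int_s^tJ_{s,r}^*(Db+Db^*)(r,Y(r))J_{s,r}\,\dif r .
\]
Since $S\ge0$, we have $\E_{s,y}|J_{s,t}v|^2\le|v|^2+\la U(s,y)v,v\ra$. So we may take
$g_{s,t}=1+|U(s,\cdot)|$. The matrix $U$ is symmetric, smooth, and bounded together with its
derivatives in $y$, which justifies the integrations by parts below. It satisfies
$U(t,\cdot)=0$ and
\[
-\partial_sU=\cL U+b\cdot\nabla U-SU-US+Db^*(I+U)+(I+U)Db .
\]

Let $p\ge2$, and set
\[
w=(1+|U|^2)^{1/2},\qquad\rho=w^{(p-2)/2},\qquad\cM(s)=\int w^p\,\dif\mu.
\]
Pair the equation with $\rho^2U$ and integrate against $\mu$. This gives
$-\frac1p\cM'=-\cD+I_1+I_2$, where
\begin{gather*}
\cD=\int\rho^2\Big[\tfrac12|\nabla U|^2+\tfrac{p-2}2|\nabla w|^2+2\tr(USU)\Big]\dif\mu,\\
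I_1=\int\rho^2w\,b\cdot\nabla w\,\dif\mu,\qquad
I_2=2\sum_{i,k}\int\rho(I+U)_{ki}\,\xi_k\cdot\nabla b_i\,\dif\mu,
\end{gather*}
and $\xi_k$ is the $k$-th column of $\rho U$. As $|\nabla w|\le|\nabla U|$, we have
$I_1\le N(p\cD\cM)^{1/2}$.

Put $G=\rho\big(|\nabla U|+\frac{p-2}2|\nabla w|\big)$. By the Cauchy--Schwarz inequality,
\[
G^2\le p\rho^2\big(\tfrac12|\nabla U|^2+\tfrac{p-2}2|\nabla w|^2\big).
\]
Also $|\nabla\rho|=\frac{p-2}2\rho|\nabla w|/w$, so that $|\nabla(\rho U)|\le G$. Applying
\eqref{bochner} to each column, we find
\begin{equation}\label{gaff}
\sum_k\int(\nabla^*\xi_k)^2\dif\mu\le\int\big[G^2+2\rho^2\tr(USU)\big]\dif\mu\le p\cD .
\end{equation}
We now move the derivative off $b$:
\[
I_2=2\int\rho\sum_k\big((I+U)b\big)_k\nabla^*\xi_k\,\dif\mu
-2\int\sum_{i,k}b_i\,\xi_k\cdot\nabla\big(\rho(I+U)_{ki}\big)\dif\mu .
\]
We have $|(I+U)b|\le N(1+|U|)\le\sqrt2Nw$. By \eqref{gaff}, the first term is at most
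$2\sqrt2N(p\cD\cM)^{1/2}$. The integrand of the second term is bounded in absolute value by
\[
N\rho^2|U||\nabla U|+N\rho|U|(1+|U|)|\nabla\rho|\le\sqrt2N\rho wG,
\]
so that term is also at most $2\sqrt2N(p\cD\cM)^{1/2}$. Altogether,
\[
-\tfrac1p\cM'\le-\cD+8N(p\cD\cM)^{1/2}\le16pN^2\cM.
\]
Since $\cM(t)=1$, we get $\|w(s,\cdot)\|_{L^p(\mu)}\le\exp(16pN^2(t-s))$ for all $p\ge2$.

Finally, $1+|U|\le(1+\eta)w^{2/\eta}$. This is clear if $|U|\le\eta$, and otherwise it follows
from Bernoulli's inequality $(1+|U|^2)^{1/\eta}\ge1+|U|^2/\eta$. The bound for $w$ with exponent
$2p/\eta$ finishes the proof.
\end{proof}

In infinite dimensions the invariant measure gives no direct information about a given starting
point. The next lemma supplies the link, by using exponents $p$ of order $1/s$ at time $s$.

\begin{lemma}\label{point}
For $\eps\in(0,1)$ there are $r>0$ and $C$, depending only on $\eps,N,T$, such that the
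following holds. Along the solution of \eqref{smooth}, for $0<s<t\le T$ and every
$\cF_s$-measurable vector $v$,
\[
\E|J_{s,t}v|\le C\,\mu(B(x,r))^{-1/8}s^{-\eps}\|v\|_{L^2(\Omega)}.
\]
\end{lemma}
\begin{proof}
Let $F\ge0$ and $r>0$. By \eqref{girs} and \eqref{harnack}, for $y\in B(x,r)$,
\[
\big(\E F(Y(s))\big)^4\le e^{2N^2T}\big(P_s(F^2)(x)\big)^2\le e^{2N^2T+r^2/s}P_s(F^4)(y).
\]
Integrate in $y$ against $\mu$. With $\Theta=e^{2N^2T}/\mu(B(x,r))\ge1$, we obtain for $q\ge1$
\begin{equation}\label{transfer}
\|F(Y(s))\|_{L^q(\Omega)}\le\big(\Theta e^{r^2/s}\big)^{1/(4q)}\|F\|_{L^{4q}(\mu)}.
\end{equation}

Let $s_j=(2^js)\wedge t$, and let $k$ be the first index with $s_k=t$. Then
$k\le1+\log_2(T/s)$, $s_{j+1}-s_j\le s_j$, and $\sum_{j<k}\sqrt{s_j}\le4\sqrt T$. Put
$G_j=g_{s_j,s_{j+1}}(Y(s_j))$. By Lemma \ref{Lp} and the Markov property, the sequence
$|J_{s,s_i}v|^2\prod_{j<i}G_j^{-1}$, $0\le i\le k$, is a supermartingale. The Cauchy--Schwarz
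inequality then gives
\begin{equation}\label{cs}
\E|J_{s,t}v|\le\|v\|_{L^2(\Omega)}\Big(\E\prod_{j<k}G_j\Big)^{1/2}.
\end{equation}

We choose
\[
\eta=\frac\eps3,\qquad c=\frac{\eta^3}{256N^2},\qquad r^2=4c\eta,\qquad
q_j=\frac c{s_j}+4\sqrt{\frac T{s_j}} .
\]
Then $\sum_{j<k}1/q_j\le1$. By \eqref{transfer} and Lemma \ref{Lp},
\begin{align*}
\log\|G_j\|_{L^{q_j}(\Omega)}
&\le\frac{\log\Theta}{4q_j}+\frac{r^2}{4q_js_j}+\eta+\frac{256N^2q_js_j}{\eta^2}\\
&\le\frac{\log\Theta}{4q_j}+3\eta+\frac{1024N^2\sqrt{Ts_j}}{\eta^2}.
\end{align*}
H\"older's inequality yields
\[
\log\E\prod_{j<k}G_j\le\tfrac14\log\Theta+\eps k+4096N^2T/\eta^2 .
\]
Since $e^{\eps k/2}\le2(T/s)^\eps$, the lemma follows from \eqref{cs}.
\end{proof}

We now return to {\bf(H3)}. Let $\mu_n$ and $P^n_t$ be the invariant measure and the semigroup
associated with $\varphi_n$.

\begin{lemma}\label{ball}
For every $r>0$, $\liminf_n\mu_n(B(x_n,r))>0$.
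\end{lemma}
\begin{proof}
The variables $|\Phi_n(W)(T)-x_n|$ are bounded in probability, and by \eqref{harnack} their
variances are at most $T$. So their means are bounded. Let $m_n=\int|y-x_n|\mu_n(\dif y)$.
Comparison with a stationary solution driven by the same noise gives
\[
m_n\le e^{-c_0T}m_n+\E|\Phi_n(W)(T)-x_n|.
\]
Hence $m_n$ is bounded, and there is $R$ with $\mu_n(B(x_n,R))\ge1/2$ for all $n$.

As $\Phi(W)$ is continuous at time $0$, there is $t>0$ such that
$P_t^n1_{B(x_n,r)}(x_n)\ge1/2$ for all large $n$. By \eqref{harnack},
$P^n_t1_{B(x_n,r)}\ge\frac14e^{-R^2/t}$ on $B(x_n,R)$. Integrating against $\mu_n$ gives
$\mu_n(B(x_n,r))\ge\frac18e^{-R^2/t}$.
\end{proof}

Let $\Pi_n$ be the projection onto $\R^{d_n}$. For bounded progressively measurable $\beta$, the
process $\Phi_n(W^\beta)$ solves \eqref{lang} with the additional forcing $\Pi_n\beta$. By
equivalence of laws, it converges in probability to $\Phi(W^\beta)$. Monotonicity of
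$\nabla\varphi_n$ gives
\begin{equation}\label{contr}
|\Phi(W^\beta)(t)-\Phi(W^{\beta'})(t)|\le\int_0^t|\beta-\beta'|\dif s,
\end{equation}
first for $\Phi_n$ and then in the limit.

Call $b$ \emph{cylindrical} if, for some $k$, it takes values in $\R^k$ and is a $C_b^\infty$
function of $t$ and the first $k$ coordinates. For such $b$, Picard iteration based on
\eqref{contr} gives a solution $X^b$ of \eqref{eqPhi} adapted to $W$.

\begin{lemma}\label{cyl}
Estimate \eqref{stab} holds for cylindrical $b,b'$.
\end{lemma}
\begin{proof}
For $\theta\in[0,1]$, let $Y_n^\theta$ solve \eqref{smooth} with potential $\varphi_n$, starting
point $x_n$ and drift $\Pi_n((1-\theta)b+\theta b')$. Let $J^\theta$ be the corresponding
Jacobian. Then
\[
\partial_\theta Y_n^\theta(t)=\int_0^tJ^\theta_{s,t}\,\Pi_n(b'-b)(s,Y_n^\theta(s))\dif s .
\]
Lemmas \ref{point} and \ref{ball}, followed by \eqref{girs}, give for all large $n$
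\begin{equation}\label{stabn}
\E|Y_n^0(t)-Y_n^1(t)|\le
C\int_0^Ts^{-\eps}\big\|(b-b')(s,\Phi_n(W)(s))\big\|_{L^4(\Omega)}\dif s,
\end{equation}
with $C$ independent of $n$, $b$ and $b'$.

Put $\beta=b(\cdot,X^b)$ and $V_n=\Phi_n(W^\beta)$, so that $V_n\to X^b$ in probability. By
\eqref{contr} for $\Phi_n$,
\[
|Y_n^0(t)-V_n(t)|\le\mathrm{Lip}(b)\int_0^t\big(|Y_n^0-V_n|+|V_n-X^b|\big)\dif s.
\]
By Gronwall's inequality $Y_n^0\to X^b$ in probability, and likewise $Y_n^1\to X^{b'}$. Let
$n\to\infty$ in \eqref{stabn}, using Fatou's lemma on the left and dominated convergence on the
right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $\nu(\dif s,\dif y)=\dif s\,P(\Phi(W)(s)\in\dif y)$, a finite measure on $[0,T]\times H$.
Given a Borel $b$ with $|b|\le N$, choose cylindrical $b_k$ with $|b_k|\le N$ and $b_k\to b$ in
$L^2(\nu)$. By Lemma \ref{cyl} and dominated convergence, the processes $X_k=X^{b_k}$ form a
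Cauchy sequence in $L^1([0,T]\times\Omega;H)$. Let $X$ be a progressively measurable limit.

By \eqref{girs}, for every bounded Borel $f$,
\[
\E\int_0^T|f(s,X_k(s))|\dif s\le C\|f\|_{L^2(\nu)} .
\]
The same bound holds for $X$. For continuous $f$ it follows by passing to the limit. It extends
to Borel $f$ because bounded continuous functions are dense in $L^2$ of the sum of $\nu$ and the
occupation measure of $X$. Consequently,
\begin{multline*}
\E\int_0^T|b_k(s,X_k)-b(s,X)|\dif s\le C\|b_k-b_j\|_{L^2(\nu)}+C\|b_j-b\|_{L^2(\nu)}\\
+\E\int_0^T|b_j(s,X_k)-b_j(s,X)|\dif s .
\end{multline*}
Letting $k\to\infty$ and then $j\to\infty$, we see that the left side tends to zero. By
\eqref{contr}, $X_k$ converges in $L^1(\Omega;C([0,T];H))$ to
\[
X^b:=\Phi\Big(W+\int_0^\cdot b(s,X(s))\dif s\Big).
\]
Thus $X^b=X$ almost everywhere, and $X^b$ is a solution of \eqref{eqPhi} of the form
$X^b=\Psi(W)$. Estimate \eqref{stab} passes to the limit.

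For uniqueness we use the joint law of the solution and the noise, as in \cite{Ch}. Let $X$ be
any solution on any stochastic basis, and put $\tilde W=W+\int_0^\cdot b(s,X(s))\dif s$. This is
a cylindrical Wiener process under an equivalent measure $\tilde P$, with
\[
\frac{\dif P}{\dif\tilde P}=
\exp\Big(\int_0^T\la b(s,X),\dif\tilde W\ra-\frac12\int_0^T|b(s,X)|^2\dif s\Big).
\]
Since $X=\Phi(\tilde W)$, both this density and the pair $(X,W)$ are fixed functionals of
$\tilde W$. So the law of $(X,W)$ under $P$ is the same for all solutions. It is therefore the
law of $(\Psi(W),W)$, and $X=\Psi(W)$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
It suffices to check {\bf(H3)}. Let $(e_k)$ be an eigenbasis of $L$, and $c_0$ its smallest
eigenvalue. Suppose first that $\psi$ is convex with Lipschitz gradient. Take
$\varphi_n(y)=\frac12\la Ly,y\ra+\psi_n(y)$ on $\R^n$, where $\psi_n$ is a mollification of
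$\psi|_{\R^n}$ that changes the gradient by at most $1/n$, and let $x_n$ be the projection of
$x$. The stochastic convolution is continuous in $H$ \cite{DZ}, so its projections converge
uniformly. By Gronwall's inequality, $\Phi_n(W)$ converges uniformly to the mild solution. This
proves {\bf(H3)} for such $\psi$, and in particular gives (i).

For fixed $c_0$, the class of maps satisfying {\bf(H3)} is closed under convergence in
probability in $C([0,T];H)$. It remains to see that the solutions $X_\lambda$ of the equations
with $b=0$ and Moreau--Yosida potentials $\psi_\lambda$ converge as $\lambda\to0$. In case (iii)
these are the penalized equations, and their convergence is proved in \cite{NP}.

In case (ii), write $\xi_\lambda=\nabla\psi_\lambda(X_\lambda)$. We have
$\xi_\lambda\in\partial\psi(X_\lambda-\lambda\xi_\lambda)$, so monotonicity gives
\begin{equation}\label{yos}
\sup_{t\le T}|X_\lambda(t)-X_{\lambda'}(t)|^2\le
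\frac12\int_0^T\big(\lambda|\xi_{\lambda'}|^2+\lambda'|\xi_\lambda|^2\big)\dif s .
\end{equation}
The measure $e^{-2\psi_\lambda}\gamma$ is invariant for $X_\lambda$ \cite{DZ}. It lies between
$e^{-2\psi}\gamma$ and $\gamma$, and $|\nabla\psi_\lambda|\le|\partial^0\psi|$. Therefore
\[
\int\E\sup_{t\le T}|X_\lambda(t,x)-X_{\lambda'}(t,x)|^2\,e^{-2\psi(x)}\gamma(\dif x)
\le\frac{T(\lambda+\lambda')}2\int|\partial^0\psi|^2\dif\gamma .
\]
The measure $e^{-2\psi}\gamma$ has full support, because $\psi<\infty$ $\gamma$-a.e., and each
$X_\lambda$ is $1$-Lipschitz in $x$. Hence $X_\lambda(\cdot,x)$ converges for every $x\in H$.

Finally, let $X$ be a mild solution with drift $b$ and a square integrable selection $\xi_0$,
and put $\beta=b(\cdot,X)$. Inequality \eqref{yos} holds with $\lambda'=0$, $X_0=X$, and
$X_\lambda$ driven by $W^\beta$. Letting $\lambda\to0$ shows that $X$ solves \eqref{eqPhi}.
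\end{proof}

\end{document}
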